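\documentclass{llncs}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[hyphens]{url}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CalB}{\mathcal{B}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Sharp Exponential Lower Bound on the Star Number of an
$n$-Dimensional Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\section{The Star Number Problem}

In 1964, Erd\H{o}s and Rogers considered the following question from
dimension theory~\cite{ER}. If $\R^n$ is covered by closed sets of
uniformly bounded diameter, how many of the sets must one of them meet?
They conjectured that the answer is $2^{n+1}-1$, as in Lebesgue's brick
wall, where each set is counted among those that it meets. Boltyanskii had
proved this for $n=2$ in his work on two-dimensional compacta~\cite{Bol}.
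Erd\H{o}s and Rogers proved it for lattice coverings by a symmetric convex
body. For general coverings, Lebesgue's covering theorem gives the lower
bound $n+1$, and we know of no published bound that grows faster than a
polynomial. This article proves the lower bound $2^{n/2}$. The bound holds
in every normal space of dimension $n$, and it has the correct exponential
order for all of these spaces.

The \emph{star number} of a family $(F_v)_{v\in V}$ of sets is
\[
\sup_{v\in V}\ \card\{u\in V : F_u\cap F_v\ne\varnothing\}.
\]
The \emph{star number} $s(X)$ of a nonempty normal space $X$ is the least
$k\le\infty$ such that every finite open covering of $X$ is refined by a
finite closed covering with star number at most $k$. For a compact metric
space, this asks for finite closed coverings of arbitrarily small mesh. We
write $\dim X$ for the covering dimension. The following theorem is the
main result.

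\begin{theorem}[star number and dimension]\label{thm:main}
Let $X$ be a nonempty normal space.
\begin{enumerate}
\item If $\dim X\ge n$, then $s(X)\ge 2^{n/2}$.
\item If $\dim X\le n$ and $n$ exceeds an absolute constant, then
\[
s(X)\le 2^{n/2}\exp\bigl(2\sqrt{n\log n}\,\bigr).
\]
\end{enumerate}
In particular, $\dim X=(2+o(1))\log_2 s(X)$ as $\dim X\to\infty$,
uniformly over finite-dimensional normal spaces.
\end{theorem}

Let $s_n$ be the least star number of a locally finite covering of $\R^n$
by closed sets of uniformly bounded diameter. (Local finiteness excludes
such coverings as the one by single points.) A covering of this kind can be
scaled down at will and restricted to the unit cube. Hence
$s([0,1]^n)\le s_n$, and the first part of the theorem has the following
consequence.

\begin{corollary}[coverings of Euclidean space]\label{cor:euclid}
In every locally finite covering of $\R^n$ by closed sets of uniformly
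bounded diameter, some set meets at least $2^{n/2}$ of the sets.
\end{corollary}

The sets need not be convex, connected, comparable in size, or periodically
arranged. The coverings used for the second part of the theorem show that
the base $\sqrt2$ in the corollary cannot be increased
(Lemma~\ref{lemma:euclid}). Thus, the corollary is the correct form of the
conjecture of Erd\H{o}s and Rogers, up to a subexponential factor. The value
$2^{n+1}-1$ itself is too large for every $n\ge5$, even for tilings by
convex polytopes (Proposition~\ref{prop:convex}). We do not determine the
subexponential factor, and we do not decide whether $s_3=15$ or $s_4=31$.

The closest earlier result that we know is due to Frick, Hosseini, Myzelev,
Narnapatti, and Vasileuski~\cite{FHMNV}. They show that a simplicial complex
has at least $\frac12\exp(c\sqrt n\,)$ vertices if it carries a mod $2$
cohomology class of degree one with nonzero $n$th power. That theorem
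counts all the vertices of a complex, whereas the star number counts the
neighbors of a single vertex of the nerve. No exponential bound is possible
under their hypothesis, because projective space has triangulations of
subexponential size~\cite{AAK}.

\section{Definitions and Background}

\begin{definition}[partition,~essential]
Let $A,B$ be disjoint closed subsets of a space $X$. A closed set $C$ is a
\emph{partition} between $A$ and $B$ if $X\setminus C$ is the union of two
disjoint open sets, one containing $A$ and the other containing $B$. A list
$(A_1,B_1),\ldots,(A_n,B_n)$ of such pairs is \emph{essential} if
$C_1\cap\cdots\cap C_n\ne\varnothing$ whenever each $C_i$ is a partition
between $A_i$ and $B_i$.
\end{definition}

Recall that $\dim X\le n$ means that every finite open covering has a finite
open refinement in which no point lies in more than $n+1$ sets, and that
$\dim[0,1]^n=n$. We use the following standard facts. See~\cite[Ch.~3]{Eng}
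for the first two. The third follows from the second by Urysohn's lemma.

\begin{lemma}\label{lemma:standard}
Let $X$ be a normal space.
\begin{enumerate}
\item If $\dim X\ge n\ge1$, then $X$ has an essential list of $n$ pairs.
\item Every finite open covering $(U_v)$ admits a closed covering $(F_v)$
with $F_v\subset U_v$. Given finitely many closed sets $F_v$ and open sets
$W_v\supset F_v$, there are open sets $U_v$ with
$F_v\subset U_v\subset W_v$ such that $U_u$ meets $U_v$ only if $F_u$ meets
$F_v$.
\item For every finite open covering $(U_v)$, there are continuous functions
$\mu_v\ge0$ with sum $1$ such that $\mu_v$ vanishes outside $U_v$.
\end{enumerate}
\end{lemma}

By the second statement, $s(X)$ is unchanged if open refinements are used
in its definition in place of closed ones.

\begin{definition}[kernel,~$\rho$,~$K^f$]
A \emph{kernel} on a finite nonempty set $V$ is a symmetric matrix
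$K=(K_{uv})_{u,v\in V}$ with nonnegative entries. Its largest eigenvalue is
\begin{equation}\label{eqn:rayleigh}
\rho(K)=\max\Bigl\{\sum_{u,v}K_{uv}a_ua_v : \sum_v a_v^2=1\Bigr\}.
\end{equation}
For $f\in\R^V$, let $K^f$ be the kernel
\[
K^f_{uv}=K_{uv}\exp(-f_uf_v).
\]
The \emph{graph} of $K$ joins $u$ and $v$ when $K_{uv}>0$. A \emph{height}
for $K$ is a vector $p\in\R^V$ such that $|p_u-p_v|\le1$ whenever
$K_{uv}>0$.
\end{definition}

The kernels $K$ and $K^f$ have the same graph, and hence the same heights.
If the graph is connected, then the Perron--Frobenius theorem shows that
$\rho(K^f)$ is a simple eigenvalue, with a unique unit eigenvector whose
entries are all positive. This is the \emph{Perron vector}. Since the
eigenvalue is simple, the Perron vector depends continuously on $f$.

\begin{example}[intersection kernel]\label{ex:kernel}
Let $(U_v)_{v\in V}$ be a finite family of nonempty sets. Put $K_{uv}=1$ if
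$U_u\cap U_v\ne\varnothing$, and $K_{uv}=0$ otherwise. The largest row sum
of $K$ is the star number of the family. Hence $\rho(K)$ is at most the
star number.
\end{example}

For the upper bound we also need a theorem of Ordentlich, Regev, and
Weiss~\cite[Theorem~1.1]{ORW}, in the following special case.

\begin{lemma}[smooth coverings]\label{lemma:orw}
Let $C\subset\R^n$ be a convex body with $\vol(C)\ge n^4$, and let $\Lambda$
be a Haar-random lattice of covolume one. With probability tending to one
as $n\to\infty$, uniformly in $C$, we have
\[
\tfrac12\vol(C)\le\card\bigl(\Lambda\cap(C+x)\bigr)\le\tfrac32\vol(C)
\qquad\text{for all } x\in\R^n.
\]
\end{lemma}

\section{Strategy}

Let $(\mu_v)$ be a partition of unity for a fine open covering of $X$. Each
vector $f\in\R^V$ defines a \emph{cut}, the zero set of the function
$\sum_v f_v\mu_v$. At a point $x$ of the cut, the product $f_uf_v$ has mean
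zero when $u$ and $v$ are drawn independently from the distribution
$\mu(x)$. In other words, the geometric mean of the entries of a kernel, as
seen from $x$, does not change when $K$ is replaced with $K^f$.

The main estimate says that a cut can be placed between two distant sets so
that this replacement divides the largest eigenvalue by almost $\sqrt2$. We
start with the intersection kernel and make $n$ cuts. In a space of
dimension $n$, the cuts can be forced to have a common point. The geometric
mean at that point is still $1$, so the final eigenvalue is at least $1$.
Therefore, the first eigenvalue is at least about $2^{n/2}$.

\begin{remark}[the constant]
The integral kernel $\exp(-(x-y)^2/2)$ on the real line has norm
$\sqrt{2\pi}$. Multiplication by $\exp(-xy)$ turns it into the rank-one
kernel $\exp(-(x^2+y^2)/2)$, which has norm $\sqrt\pi$. The main estimate
compares an arbitrary kernel with this one.
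\end{remark}

\begin{remark}[earlier methods]
Descent through a sequence of hypersurfaces, each chosen by a variational
principle, is the method of Schoen and Yau~\cite{SY}. Papasoglu applied it
to Urysohn width~\cite{Pap}. Our comparison with the Gaussian uses monotone
reparametrization and the inequality of arithmetic and geometric means, as
in the work of Henstock and Macbeath~\cite{HM} and of Barthe~\cite{Bar}.
Here the densities to be reparametrized depend on the reparametrization
itself, and we obtain them from Brouwer's fixed point theorem.

The upper bound adapts two known ideas. A graph in which all small sets of
vertices have a common neighbor has a highly connected clique complex; see
\cite{Kah}. A generic map from an $n$-dimensional compactum to $\R^{n+1}$
has at most $n+1$ points in each fiber~\cite{Hur}. We prove the forms that
we need directly.
\end{remark}

\section{Main Estimate}

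In the next theorem, it is important that $R$ does not depend on $V$.

\begin{theorem}[main estimate]\label{thm:estimate}
For every $\delta>0$ there exists $R>0$ with the following property. Let $K$
be a kernel on $V$ and let $p$ be a height for $K$. Then there exists
$f\in\R^V$ such that $f_v>0$ whenever $p_v\ge R$, $f_v<0$ whenever
$p_v\le-R$, and
\[
\rho(K^f)\le\frac{1+\delta}{\sqrt2}\,\rho(K).
\]
\end{theorem}

\begin{proof}
For $L>0$, put $Z=\int_{-L}^L e^{-y^2}dy$. Choose first $L$ and then
$\eps>0$ so that
\begin{equation}\label{eqn:constants}
\frac{\sqrt\pi}{Z}\exp\bigl(2\eps L+\eps^2/4\bigr)\le1+\delta,
\end{equation}
and set $R=2L/\eps$. Let $Q=[-L,L]^V$. Every vector $f=g+\eps p$ with
$g\in Q$ has the required signs.

The kernels $K$ and $K^f$ are block diagonal, with one block for each
component of the graph, and $f$ can be chosen separately on each block. So
we may assume that the graph is connected. We may also assume that $K\ne0$.
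For $g\in Q$, let $\lambda(g)>0$ and $\psi(g)$ be the largest eigenvalue and
the Perron vector of $K^{g+\eps p}$. Put
\[
\lambda_*=\min_{g\in Q}\lambda(g).
\]
It is enough to show that $\lambda_*\le(1+\delta)\rho(K)/\sqrt2$.

Fix a positive integer $M$, and divide $[0,1]$ into consecutive intervals
$I_1,\ldots,I_M$ of length $1/M$. Regard a point $(g^1,\ldots,g^M)\in Q^M$
as the step function $g:[0,1]\to Q$ with value $g^j$ on $I_j$. Define
\[
w_v(t)=\psi_v(g(t))^2,\qquad m_v=\int_0^1w_v(t)\,dt.
\]
These quantities are positive, and $\sum_v w_v(t)=\sum_v m_v=1$. Define
$h_v:[0,1]\to[-L,L]$ by
\[
\frac1Z\int_{-L}^{h_v(t)}e^{-y^2}dy=\frac1{m_v}\int_0^t w_v(t')\,dt'.
\]
The function $h_v$ is a piecewise smooth increasing bijection. Away from the
endpoints of the intervals, it satisfies
\begin{equation}\label{eqn:transport}
w_v=\frac{m_v}{Z}\,e^{-h_v^2}\,h_v'.
\end{equation}
In particular,
\begin{equation}\label{eqn:mean}
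\int_0^1w_vh_v\,dt=\frac{m_v}{Z}\int_{-L}^L ye^{-y^2}dy=0.
\end{equation}

Write $h=(h_v)_{v\in V}$. The map
\[
(g^1,\ldots,g^M)\mapsto\bigl(h(1/M),h(2/M),\ldots,h(1)\bigr)
\]
is a continuous map of the cube $Q^M$ into itself. By Brouwer's theorem it
has a fixed point, which we use from now on. On $I_j$, the difference
$|g_v-h_v|$ is then at most the increase of $h_v$ over $I_j$. These increases
sum to $2L$. Hence
\begin{equation}\label{eqn:eta}
\sum_v\int_0^1|g_v-h_v|\,dt\le\eta,\qquad\text{where }\
\eta=\frac{2L\card(V)}{M}.
\end{equation}
We bound the following quantity from both sides:
\[
J=\sum_{u,v}K_{uv}\int_0^1\sqrt{w_uw_v}\;e^{-h_uh_v}\,dt.
\]

\emph{We claim that $J\le(\sqrt\pi/Z)\,\rho(K)/\sqrt2$.}
By~\eqref{eqn:transport}, for all $u$ and $v$,
\begin{align*}
\int_0^1\sqrt{w_uw_v}\;e^{-h_uh_v}\,dt
&=\frac{\sqrt{m_um_v}}{Z}\int_0^1e^{-(h_u+h_v)^2/2}\sqrt{h_u'h_v'}\;dt\\
&\le\frac{\sqrt{m_um_v}}{2Z}\int_0^1e^{-(h_u+h_v)^2/2}\,(h_u+h_v)'\,dt\\
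&\le\frac{\sqrt{2\pi}}{2Z}\sqrt{m_um_v}.
\end{align*}
Multiply by $K_{uv}$, sum, and apply~\eqref{eqn:rayleigh} to the unit vector
$(\sqrt{m_v}\,)$. This proves the claim.

\emph{We claim that
\begin{equation}\label{eqn:lowerJ}
J\ge\lambda_*\exp\bigl(-2\eps L-\eps^2/4-2(L+\eps P)\eta\bigr),
\end{equation}
where $P=\max_v|p_v|$.} Put $f(t)=g(t)+\eps p$ and
\[
\nu_t(u,v)=\frac{K_{uv}\,e^{-f_u(t)f_v(t)}\sqrt{w_u(t)w_v(t)}}
{\lambda(g(t))}.
\]
The eigenvalue equation for $\psi(g(t))$ gives $\sum_v\nu_t(u,v)=w_u(t)$.
Thus, $\nu_t$ is a symmetric probability distribution on $V\times V$ with
marginals $w(t)$. Let $\E$ denote expectation when $t$ is uniform on $[0,1]$
and $(u,v)$ has distribution $\nu_t$. By Jensen's inequality,
\begin{equation}\label{eqn:jensen}
J=\E\bigl[\lambda(g(t))\exp(f_uf_v-h_uh_v)\bigr]
\ge\lambda_*\exp\bigl(\E[f_uf_v-h_uh_v]\bigr).
\end{equation}
By the symmetry of $\nu_t$,
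\[
\E[f_uf_v-h_uh_v]
=\E[g_ug_v-h_uh_v]+2\eps\,\E[g_up_v]+\eps^2\,\E[p_up_v].
\]
We take the three terms in turn. Since $w_u\le1$, inequality~\eqref{eqn:eta}
gives $\E|g_u-h_u|\le\eta$. Both $g$ and $h$ take values in $Q$, so
\[
\E[g_ug_v-h_uh_v]\ge-2L\eta.
\]
Next, $|p_u-p_v|\le1$ on the support of $\nu_t$, and~\eqref{eqn:mean} gives
\[
\E[h_up_u]=\sum_u p_u\int_0^1w_uh_u\,dt=0.
\]
Therefore,
\[
\E[g_up_v]=\E[g_u(p_v-p_u)]+\E[(g_u-h_u)p_u]\ge-L-P\eta.
\]
Finally, $p_up_v\ge-(p_u-p_v)^2/4\ge-1/4$ on the support of $\nu_t$.
Substituting these bounds in~\eqref{eqn:jensen}, we
obtain~\eqref{eqn:lowerJ}.

Combine the two claims and let $M\to\infty$. Then $\eta\to0$, while
$\lambda_*$, $L$, $\eps$, and $P$ stay fixed. We find that
\[
\lambda_*\le\frac{\sqrt\pi}{Z}\exp\bigl(2\eps L+\eps^2/4\bigr)\,
\frac{\rho(K)}{\sqrt2}.
\]
The theorem now follows from~\eqref{eqn:constants}.
\qed\end{proof}

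\section{Successive Cuts}

We now iterate the main estimate. The result is a lower bound on the largest
eigenvalue of the intersection kernel.

\begin{lemma}[eigenvalue bound]\label{lemma:lower}
Let $X$ be a normal space with $\dim X\ge n\ge1$, and let $\delta>0$. There
is a finite open covering $\mathcal W$ of $X$ with the following property.
If a finite covering $(U_v)_{v\in V}$ of $X$ by nonempty open sets refines
$\mathcal W$, then its intersection kernel $K$ satisfies
\[
\rho(K)\ge(1+\delta)^{-n}\,2^{n/2}.
\]
\end{lemma}

\begin{proof}
Let $R$ be given by Theorem~\ref{thm:estimate}, and let
$(A_1,B_1),\ldots,(A_n,B_n)$ be an essential list. By Urysohn's lemma, there
are continuous functions
\[
\phi_i:X\to[-R-1,R+1]
\]
equal to $-R-1$ on $A_i$ and to $R+1$ on $B_i$. Since these functions are
bounded, there is a finite open covering $\mathcal W$ such that each $\phi_i$
varies by at most $1/2$ on each member.

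Let $(U_v)$ refine $\mathcal W$, and let $(\mu_v)$ be as in
Lemma~\ref{lemma:standard}. Choose points $x_v\in U_v$, and put
$p^i_v=\phi_i(x_v)$. Each $p^i$ is a height for $K$, and hence for every
kernel with the same graph. Put $K^{(0)}=K$. For $i=1,\ldots,n$, apply
Theorem~\ref{thm:estimate} to $K^{(i-1)}$ and $p^i$ to obtain a vector
$f^i$, and put $K^{(i)}=(K^{(i-1)})^{f^i}$. Then
\begin{equation}\label{eqn:iterate}
K^{(n)}_{uv}=K_{uv}\exp\Bigl(-\sum_{i=1}^n f^i_uf^i_v\Bigr),\qquad
\rho(K^{(n)})\le\Bigl(\frac{1+\delta}{\sqrt2}\Bigr)^n\rho(K).
\end{equation}

\emph{We claim that the functions $F_i=\sum_v f^i_v\mu_v$ have a common
zero.} If $x\in B_i$ and $\mu_v(x)>0$, then $x\in U_v$. Hence $p^i_v\ge R$
and $f^i_v>0$. Thus, $F_i$ is positive on $B_i$. In the same way, it is
negative on $A_i$. Its zero set is therefore a partition between $A_i$ and
$B_i$. The list is essential, so these partitions have a common point.

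\emph{We claim that $\rho(K^{(n)})\ge1$.} Let $x$ be a common zero, and
abbreviate $\mu_v(x)$ to $\mu_v$. If $\mu_u\mu_v>0$, then $x\in U_u\cap U_v$
and $K_{uv}=1$. Apply~\eqref{eqn:rayleigh} to the unit vector
$(\sqrt{\mu_v}\,)$, and then use Jensen's inequality:
\begin{align*}
\rho(K^{(n)})&\ge\sum_{u,v}\sqrt{\mu_u\mu_v}\;K^{(n)}_{uv}\\
&\ge\sum_{u,v}\mu_u\mu_v\exp\Bigl(-\sum_i f^i_uf^i_v\Bigr)\\
&\ge\exp\Bigl(-\sum_iF_i(x)^2\Bigr)=1.
\end{align*}
Together with~\eqref{eqn:iterate}, this proves the lemma.
\qed\end{proof}

\section{Euclidean Coverings}

We turn to upper bounds. The sets of a covering of $\R^n$ will be assembled
from small boxes, which are assigned to the sets in a suitable order. A box
may have a very large number of neighbors, but only a few of them will
precede it.

\begin{lemma}[ranked boxes]\label{lemma:boxes}
For every $n$ and every $\tau>0$, there is a locally finite tiling of $\R^n$
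by closed boxes of diameter at most $\tau$, together with a \emph{rank}
function from the boxes to a finite set of integers, such that
\begin{enumerate}
\item distinct boxes of equal rank are disjoint;
\item each box meets at most $n(n+1)$ boxes of lower rank.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, it is enough to find such a tiling by boxes with sides at most
$1$. We construct one by induction, with two further properties. It is
invariant under $\Z^n$, and there is a countable set $W\subset\R$ such that
any point lying in $k+1$ boxes has at least $k$ coordinates in $W$. For
$n=0$ we take a single point.

Let $\CalB$ and $W$ be given in dimension $n-1$. No point lies in more than
$n$ boxes of $\CalB$. By periodicity and compactness, every set of
sufficiently small diameter meets at most $n$ boxes of $\CalB$. Hence, for a
large integer $N$ and every $t\in\R$, each box of
\[
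\CalB'=N^{-1}\CalB+(t,\ldots,t)
\]
meets at most $n$ boxes of $\CalB$. Choose $t$ so that $W'=N^{-1}W+t$ is
disjoint from $W$. Tile $\R^n$ by the boxes
\[
P\times[j,j+\tfrac12],\qquad P'\times[j+\tfrac12,j+1],\qquad
P\in\CalB,\quad P'\in\CalB',\quad j\in\Z.
\]
Each box inherits the rank of its base. Add a constant to the ranks of the
boxes of the second kind, so that they exceed all ranks of the first kind.

The first condition is clear. A box of the first kind meets at most $(n-1)n$
boxes of lower rank. A box of the second kind meets at most
$(n-1)n+2n=n(n+1)$. To continue the induction, use the set
$W\cup W'\cup\frac12\Z$. Only points with last coordinate in $\frac12\Z$
need to be checked. If such a point lies in $k+1$ boxes of the first kind
and $k'+1$ of the second, then at least $k+k'$ of its first $n-1$
coordinates lie in $W\cup W'$, because $W$ and $W'$ are disjoint. The last
coordinate supplies one more.
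\qed\end{proof}

\begin{lemma}[Euclidean upper bound]\label{lemma:euclid}
As $n\to\infty$,
\[
s_n\le2^{n/2}\exp\bigl((1+o(1))\sqrt{n\log n}\,\bigr).
\]
\end{lemma}

\begin{proof}
Write $B(x,r)$ for a closed ball and $b(r)$ for its volume. Put
$\kappa=4n(n+1)$, and define positive numbers $r_0,r,a,D$ by
\[
b(r_0)=n^4,\qquad b(r)=\kappa n^4,\qquad a^2=r^2-r_0^2,\qquad
D^2=2r^2+2ra.
\]
Put $\tau=D/(2n)$. For large $n$, Lemma~\ref{lemma:orw} gives a lattice
$\Lambda$ that satisfies its conclusion for the balls of all three radii
$r_0$, $r$, and $D+2\tau$. Take the tiling of Lemma~\ref{lemma:boxes}, and
choose a point $x_P$ in each box $P$.

\emph{We claim that each box $P$ can be given a label
$y_P\in\Lambda\cap B(x_P,r)$ so that $|y_P-y_{P'}|\le D+2\tau$ whenever $P$
meets $P'$.} We label the boxes in order of rank. Boxes of equal rank are
disjoint, so they impose no conditions on one another. Consider a box $P$,
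and put $x=x_P$. Let $P'$ be a box of lower rank that meets $P$. Then
$|y_{P'}-x|\le r+2\tau$. Thus, $y_{P'}$ is within $2\tau$ of a point
$x+c\,\xi$, where $\xi$ is a unit vector and $0\le c\le r$.

Say that $P'$ \emph{excludes} a point $z\in B(x,r)$ if
$\langle z-x,\xi\rangle<-a$. If $z$ is not excluded, then
\[
|z-x-c\,\xi|^2\le r^2+2ca+c^2\le D^2,
\]
so that $|z-y_{P'}|\le D+2\tau$. If $z$ is excluded, then
\[
|z-x+a\,\xi|^2\le r^2-2a^2+a^2=r_0^2.
\]
Hence $P'$ excludes at most $\frac32n^4$ lattice points. All the boxes of
lower rank that meet $P$ together exclude at most $\frac32n(n+1)n^4$. The
ball $B(x,r)$ contains at least $2n(n+1)n^4$ lattice points, so a label for
$P$ remains. This proves the claim.

For $y\in\Lambda$, let $F_y$ be the union of the boxes with label $y$. This
is a closed subset of $B(y,r+\tau)$, and these sets form a locally finite
covering. If $F_y$ meets $F_z$, then $|y-z|\le D+2\tau$. The star number is
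therefore at most
\[
\tfrac32\,b(D+2\tau)
=\tfrac32\,(1+1/n)^n\,\kappa n^4\,2^{n/2}\,(1+a/r)^{n/2}.
\]
Since $(a/r)^2=1-\kappa^{-2/n}\le(2/n)\log\kappa$, the last factor is at
most
\[
\exp\sqrt{(n/2)\log\kappa}=\exp\bigl((1+o(1))\sqrt{n\log n}\,\bigr).
\]
The factors that precede $2^{n/2}$ are bounded by a polynomial in $n$.
\qed\end{proof}

\section{Convex Tiles}

The coverings of the previous section require a large dimension, and their
members need not be connected. This section gives an explicit example with
convex members. It is not needed for Theorem~\ref{thm:main}. We start from
the A15 crystal, whose Voronoi cells underlie the Weaire--Phelan
foam~\cite{WP}.

\begin{proposition}[convex tiles]\label{prop:convex}
For every $n\ge5$, there is a locally finite tiling of $\R^n$ by convex
polytopes of uniformly bounded diameter with star number at most
\[
63\cdot2^{n-5}-1<2^{n+1}-1.
\]
\end{proposition}

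\begin{proof}
Let $A=4\Z^3\cup(4\Z^3+(2,2,2))$ and
\[
B_1=(2\Z+1)\times(4\Z+2)\times4\Z,
\]
and let $B_2,B_3$ be obtained from $B_1$ by cyclic permutation of the
coordinates. Put $B=B_1\cup B_2\cup B_3$, and call the points of $A\cup B$
\emph{sites}. The squared distance between two distinct sites is $4$, $5$,
$6$, or at least $12$. It is $12$ only for two points of $A$ that differ by
$(\pm2,\pm2,\pm2)$. Call two distinct sites \emph{adjacent} if their squared
distance is at most $6$.

A site in $A$ is adjacent to four sites in each $B_i$ and to none in $A$. A
site in $B$ is adjacent to ten sites in $B$ and to four in $A$. For
$q\in B_1$, these last four are $q+(e,\pm2,0)$ and $q+(-e,0,\pm2)$, for a
suitable $e=\pm1$. For $q\in A$, let $\chi(q)\in\{0,1,2,3\}$ be the residue
of $(q_1+q_2+q_3)/2$ modulo $4$. Then $\chi$ takes all four values on the
sites of $A$ adjacent to a given site of $B$.

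\emph{We claim that distinct sites whose Voronoi cells meet are adjacent.}
The set of sites is invariant under reflection in the planes $x_i\in2\Z$.
The sites in $[0,2]^3$ are
\[
(0,0,0),\quad(2,2,2),\quad(1,2,0),\quad(0,1,2),\quad(2,0,1).
\]
Each of the eight unit cubes in $[0,2]^3$ has one of these as a vertex. So
every point of space is within $\sqrt3$ of a site, and sites whose cells meet
have squared distance at most $12$. In the case of equality, the cells would
meet at the midpoint, which is $(1,1,1)$ up to symmetry. But this point is
only $\sqrt2$ from the site $(1,2,0)$. The claim follows.

Let $C(q)$ be the cell of the site $q$. Choose distinct numbers
$\theta_q\in(0,1)$, and tile $\R^4$ by
\[
T(q,k)=C(q)\times[k+\theta_q,k+1+\theta_q],\qquad k\in\Z.
\]
The \emph{neighbors} of $T(q,k)$ are the tiles $T(q,k\pm1)$ and, for each
adjacent site $q'$, the two consecutive tiles $T(q',k')$ whose intervals meet
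that of $T(q,k)$. Every other tile is disjoint from $T(q,k)$. There are $26$
neighbors if $q\in A$ and $30$ if $q\in B$.

To tile $\R^5$, divide each column $T(q,k)\times\R$ at the following levels.
If $q\in A$, use the levels
\[
\chi(q)+4k+8\Z.
\]
If $q\in B_i$, put $c=i$ for even $k$ and $c=i+3$ for odd $k$, and use the
levels
\[
c+\theta_{q,k}+7\Z,
\]
where the numbers $\theta_{q,k}\in(0,1)$ are distinct. Neighboring columns
have no level in common. Hence a tile $T\times I$ meets at most $2+d+\ell$
other tiles, where $d$ is the number of neighbors of $T$, and $\ell$ is the
total number of levels of the neighboring columns that lie in $I$.

Suppose that $q\in A$. Then $I$ has length $8$ and integer endpoints. The two
neighbors over $q$ contribute one level each. Each of the other $24$
contributes one level, or two if its value of $c$ is congruent modulo $7$ to
the left endpoint of $I$. Each value $c=1,\ldots,6$ occurs four times. Thus,
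\[
2+d+\ell\le2+26+(2+24+4)=58.
\]
Suppose that $q\in B$. Then $I$ has length $7$ and contains exactly seven
integers. The $22$ neighbors over $B$ contribute one level each. The levels
of the eight neighbors over $A$ are the eight residue classes modulo $8$, so
these neighbors contribute seven in all. Thus,
\[
2+d+\ell=2+30+(22+7)=61.
\]
The tiling of $\R^5$ therefore has star number at most $62$.

Finally, a tiling of $\R^n$ with star number $S$ gives one of $\R^{n+1}$ with
star number $2S+1$: divide the column over each tile into unit lengths, with
a different offset modulo $1$ for each column. This doubles $S+1$, and the
proposition follows by induction.
\qed\end{proof}

\section{General Spaces}

It remains to carry the upper bound from Euclidean space to other spaces. An
embedding in $\R^{2n+1}$ would lose a factor of about $2^{n/2}$. We use a map
to $\R^{n+1}$ instead.

\begin{lemma}[transfer]\label{lemma:transfer}
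If $X$ is a nonempty normal space with $\dim X\le n$, then
\[
s(X)\le(n+1)\,s_{n+1}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal W$ be a finite open covering of $X$. Refine it to a finite open
covering in which no point lies in more than $n+1$ sets. A partition of unity
maps $X$ to the nerve $N$ of this refinement, a finite simplicial complex of
dimension at most $n$. The preimage of each open vertex star lies in a member
of $\mathcal W$. Taking preimages does not increase a star number. So it is
enough to find a finite closed covering of $N$, with star number at most
$(n+1)s_{n+1}$, that refines the covering by open vertex stars.

Subdivide $N$ so finely that, for each closed simplex $\sigma$ of the
subdivision, the union $N(\sigma)$ of the closed simplices that meet $\sigma$
lies in one of the original open stars. From now on, simplices are those of
the subdivision.

\emph{We claim that there is a map $\alpha:N\to\R^{n+1}$, affine on each
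simplex, under which no $n+2$ pairwise disjoint simplices have images with a
common point.} Such maps are specified by the images of the vertices. Fix
$n+2$ pairwise disjoint simplices. The condition that their images have no
common point is open. It is also dense. Indeed, the images can be translated
independently, and the tuples of translations that produce a common point form
a set of dimension at most
\[
(n+1)+n(n+2)<(n+1)(n+2).
\]
There are finitely many choices of the simplices, so the claim follows.

By compactness, no set of sufficiently small diameter meets the images of
$n+2$ pairwise disjoint simplices. Take a covering of $\R^{n+1}$ that attains
$s_{n+1}$, and scale it so that its members are this small. Only finitely
many members $F$ meet $\alpha(N)$. For each of them, choose a maximal family
$\sigma_1,\ldots,\sigma_k$ of pairwise disjoint simplices whose images meet
$F$. Then $k\le n+1$. By maximality, every simplex whose image meets $F$ lies
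in some $N(\sigma_i)$. Hence $\alpha^{-1}(F)$ is the union of the closed sets
\[
\alpha^{-1}(F)\cap N(\sigma_i),\qquad i=1,\ldots,k.
\]
As $F$ varies, these sets cover $N$, and each lies in an original open star.
Two of them can meet only if the corresponding members $F$ meet. Their star
number is therefore at most $(n+1)s_{n+1}$.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
The first statement is trivial for $n=0$. For $n\ge1$,
Lemma~\ref{lemma:lower} and Example~\ref{ex:kernel} give
$s(X)\ge(1+\delta)^{-n}2^{n/2}$ for every $\delta>0$. Hence
$s(X)\ge2^{n/2}$. If $\dim X\le n$, then Lemmas~\ref{lemma:transfer}
and~\ref{lemma:euclid} give
\[
s(X)\le(n+1)\,s_{n+1}\le2^{n/2}\exp\bigl((1+o(1))\sqrt{n\log n}\,\bigr),
\]
where the error term depends only on $n$. This proves the second statement.
Applying both statements with $n=\dim X$ and taking logarithms gives the
last assertion.
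\qed\end{proof}

\begin{thebibliography}{FHMNV26}

\bibitem[AAK22]{AAK}
K.~Adiprasito, S.~Avvakumov, and R.~Karasev, \emph{A subexponential size
triangulation of $\R P^n$}, Combinatorica \textbf{42} (2022), 1--8.

\bibitem[Bar98]{Bar}
F.~Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality},
Invent. Math. \textbf{134} (1998), 335--361.

\bibitem[Bol50]{Bol}
V.~G. Boltyanskii, \emph{On a property of two-dimensional compacta}
(Russian), Dokl. Akad. Nauk SSSR \textbf{75} (1950), 605--608.

\bibitem[Eng78]{Eng}
R.~Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem[ER64]{ER}
P.~Erd\H{o}s and C.~A. Rogers, \emph{The star number of coverings of space
with convex bodies}, Acta Arith. \textbf{9} (1964), 41--45.

\bibitem[FHMNV26]{FHMNV}
F.~Frick, K.~Hosseini, E.~Myzelev, A.~Narnapatti, and A.~Vasileuski,
\emph{Superpolynomial lower bounds for vertex numbers of real projective
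space triangulations via a topological Figiel--Lindenstrauss--Milman
theorem}, 2026, arXiv:2609.10402.

\bibitem[HM53]{HM}
R.~Henstock and A.~M. Macbeath, \emph{On the measure of sum-sets. I. The
theorems of Brunn, Minkowski, and Lusternik}, Proc. London Math. Soc. (3)
\textbf{3} (1953), 182--194.

\bibitem[Hur33]{Hur}
W.~Hurewicz, \emph{\"Uber Abbildungen von endlichdimensionalen R\"aumen auf
Teilmengen Cartesischer R\"aume}, Sitzungsber. Preuss. Akad. Wiss. (1933),
754--768.

\bibitem[Kah09]{Kah}
M.~Kahle, \emph{Topology of random clique complexes}, Discrete Math.
\textbf{309} (2009), 1658--1671.

\bibitem[ORW23]{ORW}
O.~Ordentlich, O.~Regev, and B.~Weiss, \emph{Bounds on the density of smooth
lattice coverings}, 2023, arXiv:2311.04644.

\bibitem[Pap20]{Pap}
P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30}
(2020), 574--587.

\bibitem[SY79]{SY}
R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive
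scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem[WP94]{WP}
D.~Weaire and R.~Phelan, \emph{A counter-example to Kelvin's conjecture on
minimal surfaces}, Phil. Mag. Lett. \textbf{69} (1994), 107--110.

\end{thebibliography}

\end{document}
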